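\documentclass[10pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{thmA}{Theorem~A}
\newtheorem*{thmB}{Theorem~B}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}

\begin{document}

\title{Analytic moduli for first return maps of hyperbolic polycycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marde\v si\'c and Resman classified parabolic Dulac germs by their formal class and an infinite sequence of horn maps. We determine which of these analytic classes contain the first return map of a hyperbolic polycycle of a planar analytic vector field. They are exactly those whose $j$-th horn map is univalent on a disc of radius $\exp(-(2+|j|)^N)$, for some $N$. Every symmetric sequence with this property is realized by a polycycle, together with any finite jet of the Dulac series, and the number of saddles is bounded independently of the sequence. Some parabolic Dulac germs are not conjugate to any such first return map.
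\end{abstract}

\maketitle

\section{Introduction}

The first return map of a hyperbolic polycycle of a planar analytic vector field has a power-logarithmic asymptotic expansion and extends to a standard quadratic domain \cite{Il,IY}. Germs with these two properties are called \emph{Dulac germs}. Those that are not tangent to the identity are conjugate to their leading term \cite{PRRS,Pe}. For the parabolic ones, Marde\v si\'c and Resman \cite[Theorem~B]{MR1} proved an analogue of the \'Ecalle--Voronin classification \cite{Vo}: the formal class and a symmetric sequence of \emph{horn maps}, indexed by $j\in\Z$, determine the analytic class. The $j$-th horn map is defined on a disc of radius at least $K_1\exp(-Ke^{C\sqrt{|j|}})$.

Being a Dulac germ is only a necessary condition for being a first return map. The classification therefore leaves open which moduli occur for vector fields. In \cite{MR2}, sequences of horn maps are realized by generalized Dulac germs on smaller domains, and on quadratic domains by germs for which no Dulac expansion is claimed. No vector field is constructed there. Panazzolo, Resman and Teyssier \cite{PRT} characterize the return maps of complex loops with \emph{one} saddle by a functional equation, and study them up to conjugacies that are holomorphic at the origin. Buzzi, Gasull and Santana \cite{BGS} construct polycycles with prescribed hyperbolicity ratios.

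Here we answer the question for arbitrary hyperbolic polycycles. The radii of their horn maps satisfy the much stronger bound $\exp(-(2+|j|)^N)$, and this bound is the only restriction.

The main work is the realization. We prescribe infinitely many horn maps by choosing only $24$ analytic germs, which are used as regular transitions. Resonant saddles move the singularities of such a germ to different places on different levels of the Riemann surface of the logarithm. We arrange that each horn has its own highest singularity, and use that singularity to adjust the horn map. To keep the germs from disturbing the dynamics on distant levels, we insert them through iterated commutators.

The commutator estimate is of the kind used by Ghys \cite{Gh}. Placing singularities in convex position is borrowed from the theory of exponential series \cite{Le}. Cauchy integrals are a classical tool for realizing moduli, and are also used in \cite{MR2}.

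\section{Main definitions}

We work in the logarithmic chart $\zeta=-\log z$, and write $\D(\zeta,r)$ for an open disc. For $C>0$, we call
$$
\mathcal Q_C=\{\Re\zeta>C(1+|\Im\zeta|)^{1/2}\},\qquad
\mathcal E_C=\{\Re\zeta>C\log(2+|\Im\zeta|)\}
$$
a \emph{quadratic} and a \emph{logarithmic} domain. Each $\mathcal Q_C$ contains a standard quadratic domain of \cite{IY,MR1}, and conversely.

\begin{defi}
A \emph{Dulac series} is a real series $\widehat f=a\zeta+b+\sum_iP_i(\zeta)e^{-\lambda_i\zeta}$, where $a>0$, the $P_i$ are polynomials, and the $\lambda_i>0$ increase in a finitely generated semigroup. The summands of $\sum_i$ are its \emph{blocks}. Its \emph{$K$-jet} $f^{\leq K}$ is obtained by dropping the blocks with $\lambda_i>K$.

A \emph{Dulac germ} is a function $f$, holomorphic on a quadratic domain and real on $\R$, with a Dulac series such that, for every $K$, $f-f^{\leq K}=O(e^{-K'\zeta})$ uniformly, for some $K'>K$. It is \emph{parabolic} if
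\begin{equation}\label{eq:par}
\widehat f=\zeta+P(\zeta)e^{-\lambda\zeta}+\ldots,\qquad P\neq0.
\end{equation}
\end{defi}

We put $d=\deg P$. Passing to the inverse, we always assume that the leading coefficient of $P$ is positive. Conjugation by a real translation makes it equal to $1$, and the germ is then \emph{normalized}. The formal invariants of \cite{MR1} are $(\alpha,m,\rho)$, where $\alpha=\lambda+1$, $m=-d$, and $\rho$ is given by \eqref{eq:res} below.

\begin{defi}[see {\cite[Definition~2.4]{MR1}}]
Two parabolic Dulac germs are \emph{analytically conjugate} if their normalizations have the same formal invariants and are conjugated by a map $h=\zeta+o(1)$ holomorphic on a quadratic domain.
\end{defi}

By a \emph{hyperbolic polycycle} we mean a polycycle of a real analytic vector field, defined in a neighborhood of it in $\R^2$, which has only hyperbolic saddles as vertices and has a first return map on one side. This map is computed on an analytic transversal.

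The horn maps of a parabolic Dulac germ compare its Fatou coordinates on consecutive petals. We recall their construction in Section~\ref{sec:horn}. With suitable additive constants in the Fatou coordinates, they have the form
\begin{equation}\label{eq:horn}
E_j(s)=s+\sum_{n\geq1}A_{j,n}e^{2\pi ins},\qquad j\in\Z,\quad \Im s\gg0 .
\end{equation}
Those with $j<0$ are the mirror images of those with $j\geq0$. We call the array $A=(A_{j,n})_{j\geq0,\,n\geq1}$ the \emph{modulus} of the germ. It is defined up to the changes $A_{j,n}\mapsto e^{(-1)^j2\pi inc}A_{j,n}$, $c\in\R$.

\begin{defi}
An array of complex numbers $(A_{j,n})_{j\geq0,\,n\geq1}$ is \emph{tempered} if there exists $N$ such that
\begin{equation}\label{eq:temp}
|A_{j,n}|\leq\exp\big(n(2+j)^N\big)\quad\text{for all } j,\,n.
\end{equation}
\end{defi}

Up to numbering and inversion, the germs $t\mapsto t\exp(2\pi i\sum_nA_{j,n}t^n)$ are the horn maps $h_0^i,h_\infty^i$ of \cite{MR1}, normalized to be tangent to the identity. By the Cauchy and Koebe estimates, the modulus is tempered if and only if they are univalent on discs of radii $\exp(-(2+|j|)^N)$, for some $N$.

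\section{Main theorems}

\begin{thmA}[Realization by polycycles]
Let $\widehat f$ be a parabolic Dulac series \eqref{eq:par}, let $K\geq\lambda$, and let $A$ be any tempered array. There exists a hyperbolic polycycle whose first return map has the $K$-jet of $\widehat f$ and the modulus $A$.

The number of its saddles is bounded in terms of $K$ and the $K$-jet alone. Up to time reversal, each saddle is, in analytic coordinates, linear or equal to $x\partial_x-y(1+axy)\partial_y$, $a\in\R$.
\end{thmA}

In particular, one horn map $E_j$, $j\geq0$, can be nontrivial while all the others with $j\geq 0$ are the identity. So none of them can be omitted from the classification, even for first return maps.

\begin{thmB}[Analytic classes of first return maps]
For every integer $m\leq0$ there is a number $s(m)$ such that the following are equivalent for a parabolic Dulac germ $f$ with formal invariants $(\alpha,m,\rho)$:
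\begin{enumerate}
\item $f$ is analytically conjugate to the first return map of a hyperbolic polycycle;
\item the same holds with a polycycle having at most $s(m)$ saddles;
\item the modulus of $f$ is tempered.
\end{enumerate}
There exist parabolic Dulac germs for which these conditions fail.
\end{thmB}

The number $s(m)$ given by the proof is very large, and we do not try to optimize it. As in \cite{MR1}, the conjugacy is not required to be a Dulac germ.

\section{A group of first return maps}

The corner map of $x\partial_x-ay\partial_y$, from $\{y=1\}$ to $\{x=1\}$, is the dilation $\zeta\mapsto a\zeta$. Along $x\partial_x-y(1+axy)\partial_y$, the function $1/(xy)$ has derivative $a$. The corner map of this saddle is therefore $u\mapsto u+a\log u$ in the coordinate $u=1/z=e^\zeta$, that is,
$$
L_a(\zeta)=\zeta+\log(1+a\zeta e^{-\zeta}).
$$
Let $\mathcal P$ be the group whose \emph{generators} are the dilations, the maps $L_a^{\pm1}$, and the increasing real analytic diffeomorphisms of $(\R,0)$ in the variable $z$. It contains
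$$
M_{\nu,c}(\zeta)=\zeta+ce^{-\nu\zeta},\qquad \nu>0,\ c\in\R,
$$
since this map is analytic in the variable $e^{-\nu\zeta}$.

We say that a Dulac germ $f=a\zeta+\ldots$ is of \emph{logarithmic type} if $f-a\zeta$ extends to a bounded holomorphic function on a logarithmic domain.

\begin{lem}\label{lem:glue}
A product of $s$ generators of $\mathcal P$ is the first return map of a hyperbolic polycycle with $s$ saddles of the kind described in Theorem~A.
\end{lem}

\begin{lem}\label{lem:log}
The first return map of a hyperbolic polycycle is of logarithmic type. If $f$ is of logarithmic type and $K>0$, then $f-f^{\leq K}=O(e^{-K\zeta})$ on some logarithmic domain.
\end{lem}

\begin{lem}\label{lem:jet}
\begin{enumerate}
\item For $p\in\Z_{\geq0}$, $\mu>0$ and real $c\neq0$, some element of $\mathcal P$ has the form $\zeta+c\zeta^pe^{-\mu\zeta}+($smaller terms$)$. It is a product of a number of generators that depends only on $p$.
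\item Every jet of a parabolic Dulac series is the jet of an element of $\mathcal P$.
\end{enumerate}
\end{lem}

The proofs are in the Appendix. The first two lemmas rest on standard arguments. For the domains of corner maps, see also \cite{Il,Te,PRT}.

\section{Fatou coordinates and horn maps}\label{sec:horn}

We redo the constructions of \cite{MRRZ,MR1} in a form that gives estimates uniform in $j$.

\begin{lem}\label{lem:w}
Let $f$ be a parabolic Dulac germ. There are $\varepsilon_0>0$ and a function $w$, real on $\R$ and depending only on the $11\lambda$-jet of $f$, such that on a logarithmic domain, as $|\zeta|\to\infty$,
\begin{equation}\label{eq:w}
w=\frac{e^{\lambda\zeta}}{\lambda P(\zeta)}\big(1+o(1)\big),\qquad
w'=\frac{e^{\lambda\zeta}}{P(\zeta)}\big(1+O(|w|^{-\varepsilon_0})\big).
\end{equation}
The map $\log w$ is univalent there. The image and the preimage of a logarithmic $($quadratic$)$ domain contain a logarithmic $($quadratic$)$ domain. Moreover,
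\begin{equation}\label{eq:abel}
w\circ f=w+1+O(|w|^{-9})
\end{equation}
on a quadratic domain, and on a logarithmic domain if $f$ is of logarithmic type.
\end{lem}

\begin{proof}
Let $\mu\geq 0$ run over the finite sums of the numbers $\lambda$ and $\lambda_i-\lambda$. For $S\in\R[\zeta,1/P]$, Taylor's formula shows that the formal integral of $Se^{(\lambda-\mu)\zeta}$ from $\zeta$ to $\widehat f(\zeta)$ is $PSe^{-\mu\zeta}$ plus blocks of larger exponent. So there is a unique sum
$$
\psi=\sum_{\mu\leq10\lambda}S_\mu e^{(\lambda-\mu)\zeta},\qquad S_\mu\in\R[\zeta,1/P],\quad S_0=1/P,
$$
whose integral is $1$ up to blocks of exponent larger than $10\lambda$. It depends only on the $11\lambda$-jet. Let $w$ be a real primitive of $\psi$.

Put $w_0=e^{\lambda\zeta}/(\lambda P)$. On a logarithmic domain, $(w-w_0)'=o(w_0)$, and $|w_0|$ grows exponentially along horizontal rays. On the boundary of that domain, $w$ and $w_0$ grow at most polynomially. Integrating along horizontal rays, we get \eqref{eq:w} on a smaller logarithmic domain.

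Now $\log w$ differs by $o(1)$ from $\lambda\zeta-\log(\lambda P)$, which is bi-Lipschitz on a right half-plane. Rouch\'e's theorem gives the assertions on $\log w$. Finally, \eqref{eq:abel} follows from Taylor's formula and, on a logarithmic domain, from Lemma~\ref{lem:log}.
\end{proof}

Let $\res(f)$ be the coefficient of $1/\zeta$ in the expansion of $S_\lambda$ at infinity. It is the coefficient of $\log\zeta$ in the formal Fatou coordinate. By \cite[Section~6.2]{MR1}, the latter is the composition of the Fatou coordinate of the normal form with a transseries without iterated logarithms. Comparing the coefficients of $\log\zeta$, we get
\begin{equation}\label{eq:res}
\res(f)=m/2+\rho .
\end{equation}

We use $w$ as a chart with values in the Riemann surface of the logarithm. Estimate \eqref{eq:abel} holds for $|\arg w-j\pi|<2\pi$, $|w|>\ell_j$, where $\ell_j=\exp(C\sqrt{1+|j|})$. If $f$ is of logarithmic type, we may take $\ell_j=(2+|j|)^N$. Summing \eqref{eq:abel} along orbits, we obtain the Fatou coordinates
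$$
\Psi_j=\lim_{l\to(-1)^j\infty}(f^{\circ l}-l),
$$
which are attracting for even $j$ and repelling for odd $j$. Uniformly in $j$, the difference $\Psi_j-w$ is $O(|w|^{-8})$ for $|\arg w-j\pi|\leq3\pi/4$, $|w|>2\ell_j$, and is $O(|\Im w|^{-8})$ on the two adjacent half-planes $|\Im w|>2\ell_j$.

The \emph{$j$-th horn} is $H_j=\{j\pi<\arg w<(j+1)\pi\}$. On it we use the coordinate $w_j=(-1)^jw$, and we call $\Im w_j$ the \emph{height}. One of $\Psi_j,\Psi_{j+1}$ is attracting and the other is repelling. The horn map $E_j$ is $\Psi_{\rm att}\circ\Psi_{\rm rep}^{-1}$, written in the coordinate $w_j$. The function $E_j-\id$ is $1$-periodic, bounded by $1$ for heights at least $3\ell_j$, and tends to $0$ at $i\infty$. This gives \eqref{eq:horn}, with
\begin{equation}\label{eq:upper}
|A_{j,n}|\leq e^{6\pi n\ell_j}.
\end{equation}

The next proposition is a form of \cite[Theorem~B]{MR1}. We include its short proof.

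\begin{prop}\label{prop:class}
Let $f,g$ be normalized parabolic Dulac germs with the same formal invariants. If their moduli are equal, they are analytically conjugate. If they are analytically conjugate and one modulus is tempered, then so is the other.
\end{prop}

\begin{proof}
Suppose that the moduli are equal. The maps $(\Psi_j^g)^{-1}\circ\Psi_j^f$, defined for $|\arg w-j\pi|<2\pi/3$ and $|w|>C\ell_j$, then agree on overlaps. They define a conjugacy on a quadratic domain, which is $w+O(|w|^{-8})$ in the charts of $f$ and $g$. By \eqref{eq:w}, it is $\zeta+o(1)$.

Conversely, a conjugacy $h=\zeta+o(1)$ is $w(1+o(1))$ in these charts. So $\Psi_j^g\circ h\circ(\Psi_j^f)^{-1}-\id$ is $1$-periodic and $o(w)$ in the sector $|\arg w-j\pi|<2\pi/3$. It extends to an entire periodic function that is $o(w)$, hence to a constant $c_j$. The series \eqref{eq:horn} have no constant terms, so $c_j=c_{j+1}$. Thus the horn maps of $f$ and $g$ are conjugated by a single translation of $w$, and this preserves temperedness.
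\end{proof}

\section{Control points in the horns}\label{sec:control}

Fix a parabolic germ $f_0\in\mathcal P$, its chart $w$, and a tempered array $A$. Choose $N$ so large that \eqref{eq:temp} holds, and that \eqref{eq:w} and \eqref{eq:abel} hold for $f_0$ in the region
\begin{equation}\label{eq:region}
|w|>(2+|\arg w|)^N.
\end{equation}
Choose $k>200+16d+4N+40/\varepsilon_0$ such that \emph{$4k$ is an odd integer}.

We change the coordinate: the old $\zeta$ equals $\frac k\lambda M(\zeta)$, where $M(\zeta)=\zeta+e^{-\zeta/2}$. This change belongs to $\mathcal P$. In the new coordinate, with $u=e^\zeta$ and a new polynomial $P$ of degree $d$,
\begin{equation}\label{eq:wnew}
w=\frac{u^k}{kP(\zeta)}\big(1+o(1)\big),\qquad
w'=\frac{e^{kM(\zeta)}M'(\zeta)}{P(M(\zeta))}\big(1+O(|w|^{-\varepsilon_0})\big).
\end{equation}

From now on, $J$ is a large integer. The constants $c,C>0$ do not depend on $J$ or on the index $j$ of a horn. The symbol $o(\cdot)$ refers to $J\to\infty$, uniformly in $j\geq0$.

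Let $\mathcal X$ be the set of the six functions
$$
X_{\rm O}=Qe^{\zeta/Q},\quad X_{\rm I}^\pm=u\pm2\zeta,\quad X_{\rm II}=u^2+2\zeta,\quad X_{\rm III}^\pm=y_4-\log y_4,
$$
where $Q=J^{13}$ and
\begin{gather*}
y=(u^2+\zeta)^{1/2},\qquad y_1=y-\log y,\qquad y_2=y_1+\log y_1,\\
y_3=y_2+\log y_2,\qquad y_4=y_3\pm\sqrt{y_3}.
\end{gather*}
For each $X\in\mathcal X$, the germ $\log X$ is a product of a bounded number of generators of $\mathcal P$. (The map $y\mapsto y\pm\sqrt y$ is analytic in $y^{-1/2}$.) Let $\mathcal R$ be the set of the four maps
$$
R(\zeta)=\zeta\pm e^{-q\zeta},\qquad q\in\{q_0,q_0+1\},\quad q_0=\lfloor k/2\rfloor .
$$
Finally, put $r(\zeta)=|e^\zeta|^{-20}$.

\begin{prop}\label{prop:control}
For large $J$, one can attach to each $j\geq0$ a point $\zeta_j\in H_j$ and a pair $(X_j,R_j)\in\mathcal X\times\mathcal R$ with the properties below. Put
\begin{gather*}
U_j=|e^{\zeta_j}|,\quad\kappa_j=|w(\zeta_j)|,\quad\omega=w_j-w_j(\zeta_j),\quad\Omega_j=\{\Im\omega>-U_j\}\subset H_j,\\
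p_j=X_j(\zeta_j),\qquad s_j=\frac{dX_j}{d\omega}(\zeta_j),\qquad B_j=\{|x-p_j|\leq2|s_j|\},
\end{gather*}
and let $B_j^*$ be the complex conjugate of $B_j$.
\begin{enumerate}
\item We have $U_j\geq c(j+J)^{1/4}$, $\ cU_j^{k-4d}\leq\kappa_j\leq CU_j^k$, $\ \Im w_j(\zeta_j)\geq c\kappa_j$ and $|s_j|\leq CU_j^2/\kappa_j$. On $\Omega_j$, $|u|\geq cJ^{1/4}$. The sequence $(p_j)$ is bounded.
\item Each $X\in\mathcal X$ continues analytically from $\Re\zeta=+\infty$ to $\Omega_j$ and to the discs $\D(\zeta_0,c)$, $\zeta_0\in\Omega_j$. There, $|X'|\geq c$ and $|X''|\leq C|X'|$.
\item Let $\zeta_0\in\Omega_j$, $\zeta\in\D(\zeta_0,r(\zeta_0))$ and $j'\geq0$. Then $X_{j'}(\zeta)\notin B_{j'}^*$. If $X_{j'}(\zeta)\in B_{j'}$, then $j'=j$ and $|\omega(\zeta)|\leq3$.
\item The number $\tau_j=R_j(\zeta_j)-\zeta_j$ satisfies $\Im\big(w_j(\zeta_j)\tau_j\big)\geq c\kappa_j|\tau_j|$.
\end{enumerate}
\end{prop}

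By (1) and the choice of $k$, the discs in (2) lie in the region \eqref{eq:region}.

\begin{proof}
\emph{Step 1. Continuation of $X_{\rm III}^\pm$.}
Consider a simply connected domain in which each point is joined to $\Re\zeta=+\infty$ by a path of slope $o(1)$. Suppose that, on this domain, $1/u=o(1)$ and
\begin{equation}\label{eq:abc}
|u|\geq c|\zeta|^{1/4},\quad|u^2+\zeta|\geq c(|u|^2+|\zeta|),\quad|u\pm\zeta|\geq c(|u|+|\zeta|).
\end{equation}
These inequalities persist on discs of a fixed radius. Where $|u|\geq|\zeta|^{3/2}$, the quotients $y/u$ and $y_i/u$ are close to $1$, and we continue from there.

That region is reached along a path of length $O(\log|\zeta|)$. The logarithms of $y/u$ and $(u\pm\zeta)/u$ have bounded derivatives, so they are $O(\log|\zeta|)$. Also $|y|\asymp|u|+|\zeta|^{1/2}$ and $y=u+O(|\zeta|^{1/2})$. We obtain successively
\begin{gather*}
y_1=(u-\zeta)(1+o(1)),\qquad y_2=y+O(\log|\zeta|),\\
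y_3=y+\zeta+O(\log|\zeta|)=(u+\zeta)(1+o(1)),\qquad y_4=y_3(1+o(1)).
\end{gather*}
So $X=X_{\rm III}^\pm$ is holomorphic, and
$$
X=y\pm\sqrt{y_3}+O(\log|\zeta|),\qquad X'=(1+o(1))\,u^2/y .
$$
In particular $|X'|\geq c$, and $|X''|\leq C|X'|$ by Cauchy's estimate. If $X=O(1)$ at a point, then $y^2=y_3+O(|y|\log|\zeta|)$ there. Since $y^2=u^2+\zeta$, this forces
\begin{equation}\label{eq:small}
|u|^2=O\big(|\zeta|^{1/2}\log|\zeta|\big).
\end{equation}

\emph{Step 2. Three types of horns with $j\geq J$.}
Write $j=j_0+4kl$ with $0\leq j_0<4k$, and call $j_0$ the \emph{class} of $j$. Put $t=t_j=4\pi l$ and $\zeta=it+\eta$, so that $u=e^\eta$. By \eqref{eq:wnew}, in the part $|u|\leq t^2$ of $H_j$ and near it,
\begin{equation}\label{eq:height}
w_j=c_0t^{-d}\,i\,e^{k(\eta-i\theta)}\big(1+o(1)\big),\qquad\theta=\frac{\pi(2j_0+1+d)}{2k},\quad c_0>0.
\end{equation}
Up to $o(1)$, this part of the horn is given by $\Im\eta\in I=(\theta-\frac\pi{2k},\theta+\frac\pi{2k})$. We say that the class is of \emph{type I} if $I$ contains a point $\vartheta\in\frac\pi2+\pi\Z$, of \emph{type II} if $I$ contains a point $\vartheta\in-\frac\pi4+\pi\Z$, and of \emph{type III} otherwise. The interval contains at most one such point. Its ends are never such points, because $4k$ is odd.

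In type I, let $X_j$ be that one of $X_{\rm I}^\pm$ which has a zero with $u\sim2te^{i\vartheta}$. In type II, let $X_j=X_{\rm II}$, which has a zero with $u\sim\sqrt{2t}\,e^{i\vartheta}$.

In type III, enlarge $I$ slightly to a closed interval $I'$ which still contains no such point. It is useful to let $t$ be a large complex parameter in a thin sector around $\R_+$. We keep $u=e^\eta$ and $\zeta=it+\eta$, and read $\log y_i$ as $\zeta+\log(y_i/u)$, likewise for $y$, and $\sqrt{y_3}$ as $e^{\eta/2}(y_3/u)^{1/2}$. For $t\in4\pi\Z$ this changes nothing. Step~1 applies on the half-strip $\Im\eta\in I'$, $|u|\geq|t|^{1/4}$. In the range \eqref{eq:small}, up to errors $O(|t|^{-1/2}\log^2|t|)$, we have
\begin{gather*}
y=\epsilon\Big(\sqrt{it}+\frac{u^2}{2\sqrt{it}}\Big),\qquad\sqrt{y_3}=\epsilon'\Big(\sqrt{it}+\frac\epsilon2\Big),\\
\log y_1+\log y_2-\log y-\log y_4=i\pi n_0.
\end{gather*}
The last formula holds because $y_1/y_4$ is close to $-1$ and $y_2/y$ is close to $1$. By continuity, the signs $\epsilon,\epsilon'$ and the odd integer $n_0$ depend only on the class. Now
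$$
X_{\rm III}^\pm=y\pm\sqrt{y_3}+\log y_1+\log y_2-\log y-\log y_4 .
$$
For one choice of sign this has size $|t|^{1/2}$. Let $X_j$ be the function with the other sign. Then
\begin{equation}\label{eq:III}
X_j=x_0+\frac{\epsilon u^2}{2\sqrt{it}}+O(|t|^{-1/2}\log^2|t|),\qquad x_0=-\tfrac12+i\pi n_0.
\end{equation}

\emph{Step 3. The points $\zeta_j$ for $j\geq J$.}
Fix a large radius $\varrho$, independent of $J$. In types I and II, let $\mathcal C$ be the circle $|x|=\varrho$. In type III, let $\mathcal C$ be the arc of this circle in the sector with vertex $x_0$ that corresponds to $I'$ under \eqref{eq:III}. Put $\beta=1,\frac12,\frac14$ in types I, II, III.

On a fixed neighborhood of $\mathcal C$, Rouch\'e's theorem gives a branch $\zeta=it+\eta_t(x)$ of $X_j^{-1}$, holomorphic in $(t,x)$, with
$$
\eta_t=\beta\log t+\eta_\infty(x)+O(|t|^{-3\beta/4}),\qquad
\eta_t'=t^{a'}e(x)\big(1+O(|t|^{-3\beta/4})\big).
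$$
In types I and II, $a'=-1$, and $\eta_\infty$ and $e\neq0$ are constants. In type III, $a'=0$, $\eta_\infty=\frac12\log(x-x_0)+\mathrm{const}$, and $e=\eta_\infty'$.

Let $h_j(x)=w_j(it_j+\eta_{t_j}(x))$. By \eqref{eq:wnew} and the choice of $k$, we have $h_j'=e^{\Theta(t_j,x)}(1+O(t_j^{-10}))$, where
\begin{align}
\Theta(t,x)&=-i\pi j_0+kM(\eta_t)+\log M'(\eta_t)-\log P(it+M(\eta_t))+\log\eta_t'\nonumber\\
&=a\log t+\Theta_\infty(x)+(k-\tfrac12)\,t^{-\beta/2}e^{-\eta_\infty(x)/2}+O(|t|^{-3\beta/4}),\label{eq:Theta}
\end{align}
and $a$ is real. On $\mathcal C$,
$$
\frac d{d\nu}\Im h_j(\varrho e^{i\nu})=\varrho|h_j'|\cos(\nu+\arg h_j').
$$
The limit phase $\nu+\Im\Theta_\infty(\varrho e^{i\nu})$ has derivative $1$ in types I and II. In type III, for large $\varrho$, it has derivative close to $k/2$ and runs over an interval close to $[0,\pi]$, modulo $2\pi$. Hence $\Im h_j$ has a unique maximum point $p_j$ on $\mathcal C$, and
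\begin{equation}\label{eq:max}
\Im h_j(p_j)-\Im h_j(p)\geq c\,|h_j'(p_j)|\,|p-p_j|^2,\qquad p\in\mathcal C.
\end{equation}
Put $\zeta_j=it_j+\eta_{t_j}(p_j)$. Then $U_j\asymp t_j^\beta$, $\kappa_j\asymp U_j^kt_j^{-d}$, and $|X_j'(\zeta_j)|\leq C\min(t_j,U_j^2)$.

Within a class, $p_j$ tends to a point $p_\infty=\varrho e^{i\nu_\infty}$, and $\Im\zeta_j-t_j$ tends to a point $\vartheta\in I$. In types I and II this is the point $\vartheta$ of Step~2. In type III, $\vartheta\to\theta$ as $\varrho\to\infty$. We claim that
\begin{equation}\label{eq:nonreal}
\vartheta\notin\pi\Z .
\end{equation}
For large $\varrho$, the only case to exclude is $\vartheta=\theta\in\pi\Z$ in type III. Then $p_\infty-x_0\in e^{-i\pi/4}\R$. The gradient of the limit height at $p_\infty$ is parallel to $p_\infty-x_0$ and normal to the circle. Hence $x_0\in e^{-i\pi/4}\R$, which contradicts \eqref{eq:III}.

\emph{Step 4. Separation of the points $p_j$.}
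First, as the class runs over all classes that use a given $X$, the points $p_\infty$ and $\overline{p_\infty}$ are pairwise distinct. To see this, we compute $\nu_\infty$ modulo $\pi$, and use that $4k$ is odd.

In types I and II, \eqref{eq:height} gives $\nu_\infty\equiv d\pi/2-k\vartheta$. For two classes, $\vartheta-\vartheta'\in\pi\Z$. So $k(\vartheta-\vartheta')\in\pi\Z$ only if $\vartheta-\vartheta'\in4\pi\Z$, that is, only if the classes coincide. The number $k(\vartheta+\vartheta')$ is an odd multiple of $\pi/4$ in type I, and of $\pi/8$ in type II.

In type III, $\nu_\infty\to2\theta-\pi/4$ modulo $\pi$, as $\varrho\to\infty$. The difference $2\theta-2\theta'=8\pi(j_0-j_0')/(4k)$ is in $\pi\Z$ only if $j_0=j_0'$. The sum $2\theta+2\theta'-\pi/2$ is never in $\pi\Z$.

Next, consider one class. For real $t$, let $\nu(t)$ be the solution near $\nu_\infty$ of $\nu+\Im\Theta(t,\varrho e^{i\nu})\equiv\pi/2$. Then $\arg p_j=\nu(t_j)+O(t_j^{-10})$. Since \eqref{eq:Theta} holds for $t$ in a sector, it can be differentiated. This gives
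$$
\nu'(t)=\big(c_1\sin(\vartheta/2)+o(1)\big)\,t^{-1-\beta/2},\qquad c_1\neq0 .
$$
By \eqref{eq:nonreal}, $\nu$ is monotone and $|\nu'(t)|\geq ct^{-3/2}$.

Altogether, let $j,j'\geq J$ and $X_j=X_{j'}$. If $p=\overline{p_{j'}}$, or if $p=p_{j'}$ with $j'\neq j$, then
\begin{equation}\label{eq:sep}
|p-p_j|\geq c\max\big(t_j^{-3/2},t_{j'}^{-3/2}\big).
\end{equation}

\emph{Step 5. The horns with $j<J$, and the maps $R_j$.}
For $j<J$, put $X_j=X_{\rm O}$. Consider the two points where $w_j=J^{2k}e^{i\pi/4}$ and $w_j=J^{2k}e^{3i\pi/4}$. The arguments of $w_je^{-q_0\zeta}$ at these points differ by $\frac\pi2(1-q_0/k)+o(1)$. So (4) holds at one of them, with $q=q_0$ and a suitable sign. We take this point as $\zeta_j$. Then $cJ^2\leq U_j\leq J^3$.

For $j\geq J$, the argument of $w_j(\zeta_j)e^{-q\zeta_j}$ tends to $\frac\pi2+k(\vartheta-\theta)-q\vartheta$. By \eqref{eq:nonreal}, this is not in $\pi\Z$ for one of the two values of $q$. Again (4) holds with a suitable sign.

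\emph{Step 6. Verification of $(1)$--$(3)$.}
We first check \eqref{eq:abc} on $\Omega_j$. For $j<J$, we have $|u|\geq cJ^2$ and $|\Im\zeta|\leq CJ$, so $\zeta=o(u)$. For $j\geq J$, only the part $|u|\leq t^2$ matters, and there \eqref{eq:height} gives
$$
|u|^k\geq\big(\cos k(\vartheta-\theta)-o(1)\big)U_j^k\geq U_j^k/6 .
$$
Indeed, $k(\vartheta-\theta)$ is an odd multiple of $\pi/8$ in type I and of $\pi/16$ in type II, and it is small in type III. Thus $|u|\geq0.9\,U_j$. In type I we get $|u|\geq1.7t$, and in type II we get $|u|^2\geq1.5t$. The remaining inequalities in \eqref{eq:abc} hold because $\overline I$ avoids the directions in which $u\pm it$ or $u^2+it$ vanishes.

Now (1) is clear. Statement (2) follows from Step~1, where the paths are the rays $\arg w=\mathrm{const}$. It is immediate for the other four functions.

We prove (3), first for $j'<J$. The preimages of $B_{j'}$ and $B_{j'}^*$ under $X_{\rm O}$ lie within $C/\kappa_{j'}$ of the sets $\zeta_{j'}+2\pi iQ\Z$ and $\overline{\zeta_{j'}}+2\pi iQ\Z$. The nonzero translates have $|u|\leq2J^3$ and $|\zeta|\geq J^{13}$, so they violate \eqref{eq:abc}. The points $\zeta_{j'}\in H_{j'}$ and $\overline{\zeta_{j'}}\in H_{-1-j'}$ are at distance at least $c$ from all other horns. This gives (3).

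Now let $j'\geq J$, and suppose that $x=X_{j'}(\zeta)$ is within $2|s_{j'}|$ of a point $p\in\{p_{j'},\overline{p_{j'}}\}$. Then $|x|=\varrho+o(1)$. The function $X_{\rm I}^\pm$ is bounded only where $u\sim\mp2\zeta$, the function $X_{\rm II}$ only where $u^2\sim-2\zeta$, and $X_{\rm III}^\pm$ only in the range \eqref{eq:small}. By Step~2 and the lower bounds on $|u|$ just proved, it follows that $j\geq J$, $X_{j'}=X_j$, $p\in\mathcal C$ and $\zeta=it_j+\eta_{t_j}(x)$. Since $\zeta_0\in\Omega_j$,
$$
\Im\omega(\zeta)\geq-U_j-C\kappa_jU_j^{-20}.
$$
Suppose that $p\neq p_j$. We have $|s_{j'}|=o(t_{j'}^{-3})$ and $|h_j'|\geq c\kappa_j/t_j$. So \eqref{eq:max} and \eqref{eq:sep} give
$$
\Im\omega(\zeta)\leq-c\kappa_jt_j^{-4}\leq-c\kappa_jU_j^{-16},
$$
a contradiction. Hence $j'=j$ and $x\in B_j$, which implies $|\omega(\zeta)|\leq3$.
\end{proof}

\section{Proof of Theorem A: realization by polycycles}

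By Lemmas~\ref{lem:glue} and \ref{lem:jet}(2), Theorem~A follows from the next proposition, applied with $n>3K/\lambda$.

\begin{prop}\label{prop:main}
Let $f_0\in\mathcal P$ be parabolic, let $A$ be tempered, and let $n\geq34$. There exists $V\in\mathcal P$, tangent to the identity and without blocks of exponent less than $n\lambda/3$, such that $f_0\circ V$ has modulus $A$. It is a product of a number of generators bounded in terms of $n$ alone.
\end{prop}

We use the coordinate and the notation of Section~\ref{sec:control}. Constants may now depend on $n$.

\subsection{Iterated commutators}
For $R\in\mathcal R$ and a map $G$, define the words
$$
W_0=G,\qquad W_{l+1}=R^{-1}\circ W_l^{-1}\circ R\circ W_l .
$$
The rightmost letter of $W_n=W_n(G,R)$ is $G$. When the word is evaluated letter by letter, the \emph{base point} of a letter $G$ is its input, and that of a letter $G^{-1}$ is its output.

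\begin{lem}\label{lem:comm}
Let $\zeta_0\in\Omega_j$, $U=|e^{\zeta_0}|$, $r=r(\zeta_0)$ and $\tau=R(\zeta_0)-\zeta_0$. Let $G$ be holomorphic on $\D(\zeta_0,r)$, with $G-\id=o(1)$ and $G'=1+o(1)$. Then $W_n$ is defined on $\D(\zeta_0,r/2)$, and $|W_n-\id|\leq U^{-nk/3}$ there.

In the evaluation of $W_n(\zeta)$, every letter $G^{\pm1}$ except the rightmost one has a base point $\zeta+(l+o(1))\tau$, with $1\leq l\leq n$.
\end{lem}

\begin{proof}
We have $|\tau|/r\leq U^{-k/3}$. At distance $o(1)$ from $\zeta_0$, $R^{\pm1}=\id\pm\tau(1+o(1))$. Hence $G^{-1}\circ R\circ G=\id+\tau(1+o(1))$ and $W_1=\id+o(\tau)$ on the disc of radius $r-r/(2n)$.

Suppose that $|W_l-\id|\leq\varepsilon\leq|\tau|$ on a disc. Decrease its radius by $r/(2n)$. Cauchy's estimate then gives $|R\circ W_l-W_l\circ R|\leq C\varepsilon|\tau|/r$, and so $|W_{l+1}-\id|\leq C\varepsilon|\tau|/r$. This proves the first assertion.

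The base points of $W_{l+1}$ at $\zeta$ are those of $W_l$ at $\zeta$, and those of $W_l$ at $R(W_{l+1}(\zeta))=\zeta+(1+o(1))\tau$. The second assertion follows by induction.
\end{proof}

\subsection{The unknowns}
Let $\HH$ be the upper half-plane. For $p=0,2$, let $\mathcal B_p$ be the space of holomorphic functions on $\HH$ with finite norm
$$
\|\phi\|_p=\sup_{\omega\in\HH}\,(1+|\omega|)^p\,\|\phi\|_{C^{1,1/2}(\HH\cap\D(\omega,1))}.
$$
Let $\mathcal B_{\rm per}\subset\mathcal B_0$ consist of the $1$-periodic functions that vanish at $i\infty$. The operator $\Per\phi=\sum_{l\in\Z}\phi(\cdot+l)$ is bounded from $\mathcal B_2$ to $\mathcal B_{\rm per}$. The one-sided sums are bounded from $\mathcal B_2$ to $\mathcal B_0$.

We use the Plemelj--Privalov theorem \cite[Chapter~2]{Mu}. It concerns the Cauchy integral of a $C^{0,1/2}$ density on a smooth closed curve, or on a smooth arc if the density vanishes near the ends. This integral is $C^{0,1/2}$ up to the curve from each side, with norm bounded by a constant times that of the density, and its jump is the density. In particular, the projection $\Pi$ onto positive frequencies is bounded from $C^{1,1/2}(\R/\Z)$ to $\mathcal B_{\rm per}$.

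Let $\mathcal K$ be the set of sequences $(\phi_j,\gamma_j)_{j\geq0}$ in $\mathcal B_0\times\mathcal B_{\rm per}$ with
$$
\|\phi_j\|_0\leq\kappa_j^{-3},\qquad\|\gamma_j\|_0\leq\kappa_j^{-6}.
$$
We give $\mathcal K$ the topology of pointwise convergence of each component on $\HH$. By the Arzel\`a--Ascoli theorem, this coincides with $C^1$ convergence of each component on compact subsets of $\overline\HH$, and $\mathcal K$ is compact and convex.

Fix $\chi\in C_c^\infty(-1,1)$ with $\Per\chi=1$. Let $Y_j(\omega)$ be the function $X_j$ in the chart $\omega$ of $H_j$. By Proposition~\ref{prop:control}(2), $Y_j=p_j+s_j(\omega+o(1))$ for $|\omega|\leq20$. For an element of $\mathcal K$, put $Z_j=Y_j\circ(\id+\phi_j)$ and
$$
v_j(x)=\frac{s_j}{2\pi i}\int_{-1}^1\frac{\chi(\omega)\gamma_j(\omega)\,dZ_j(\omega)}{Z_j(\omega)-x},\qquad v_j^*(x)=\overline{v_j(\overline x)} .
$$
The function $v_j$ is holomorphic off the arc $Z_j([-1,1])\subset B_j$, and vanishes at infinity. Rescale by $s_j$, and apply the Plemelj--Privalov theorem to $v_j$ and, after integrating by parts, to $v_j'$. We get
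\begin{equation}\label{eq:v}
\sup|s_j^{-1}v_j|+\sup|v_j'|+\|s_j^{-1}v_j\circ Z_j\|_{C^{1,1/2}(\HH\cap\D(0,7))}\leq C\|\gamma_j\|_0 .
\end{equation}
This holds whenever $\|\phi_j\|_0\leq\varepsilon_1$, for a small absolute constant $\varepsilon_1$.

For each of the $24$ pairs $\iota=(X,R)\in\mathcal X\times\mathcal R$, define
$$
g_\iota(x)=x+\sum_{j:\,(X_j,R_j)=\iota}\big(v_j(x)+v_j^*(x)\big),\quad G_\iota=X^{-1}\circ g_\iota\circ X,\quad V_\iota=W_n(G_\iota,R).
$$
Since $\sum_j\kappa_j^{-6}=o(1)$, we have $g_\iota-\id=o(1)$ and $g_\iota'=1+o(1)$ off the arcs. The arcs lie in a bounded set, so $g_\iota$ is a real analytic diffeomorphism at $x=\infty$. Hence $V_\iota\in\mathcal P$. Let $V$ be the composition of all $V_\iota$ in a fixed order, and let $F=f_0\circ V$. The number of generators in $V$ is bounded in terms of $n$.

Let $\zeta_0\in\Omega_j$. By Proposition~\ref{prop:control}(2),(3), Lemma~\ref{lem:comm} applies at $\zeta_0$ to every $G_\iota$, unless $\iota=(X_j,R_j)$ and $|\zeta_0-\zeta_j|<2r(\zeta_j)$. It applies in this last case too if the term $v_j$ is omitted. Where it applies,
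\begin{equation}\label{eq:Vsmall}
V_\iota=\id+O(|u|^{-nk/3}),\qquad\text{hence}\qquad w\circ V_\iota=w+O(|w|^{-9}).
\end{equation}
In particular, in the original coordinate, $V$ has no blocks of exponent less than $n\lambda/3$. Since $n/3>11$, the germs $F$ and $f_0$ share the chart $w$.

\subsection{The germ $F$ in one horn}
Let $F_j$ be the cyclic permutation of the $25$ factors of $F$ in which $V_{(X_j,R_j)}$ is applied first. It is conjugate to $F$ by a product of maps $V_\iota$. By \eqref{eq:Vsmall}, it has the same horn map $E_j$. We write $F_j$ in the chart $\omega$ of $H_j$. Put $\sigma=(-1)^j$ and
$$
\mathcal N_j=F_j\circ(\id+\phi_j)-(\id+\phi_j)-\sigma .
$$

\begin{lem}\label{lem:N}
For large $J$ and every element of $\mathcal K$, the function $\mathcal N_j$ belongs to $\mathcal B_2$, and
$$
\|\mathcal N_j\|_2\leq C\kappa_j^{-4},\qquad\|\Per\mathcal N_j-\gamma_j\|_0=o(\kappa_j^{-6}).
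$$
\end{lem}

\begin{proof}
Write $\kappa=\kappa_j$. We freeze all $v_{j'}$ with $j'\neq j$ and all $v_{j'}^*$, including $v_j^*$. We let $(\phi,\gamma)=(\phi_j,\gamma_j)$ vary in the larger set
\begin{equation}\label{eq:big}
\|\phi\|_0\leq\varepsilon_1,\qquad\|\gamma\|_0\leq\kappa^{-1},
\end{equation}
and write $\mathcal N(\phi,\gamma)$ for $\mathcal N_j$. Let $g,G$ be the maps $g_\iota,G_\iota$ for $\iota=(X_j,R_j)$. Let $g^0,G^0$ be the same maps with $v_j$ omitted. On the set \eqref{eq:big}, we still have $g-\id=o(1)$ and $g'=1+o(1)$.

\emph{Step 1. Away from $\zeta_j$.}
On $\Omega_j$ we have $|w|\geq c(\kappa+|\omega|)$. By \eqref{eq:abel} and \eqref{eq:Vsmall},
\begin{equation}\label{eq:far}
|F_j(\omega)-\omega-\sigma|\leq C|w|^{-9}\leq C\kappa^{-7}(1+|\omega|)^{-2}
\end{equation}
at the points of $\Omega_j$ with $|\zeta-\zeta_j|\geq2r(\zeta_j)$. If $\gamma=0$, this holds on all of $\Omega_j$.

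\emph{Step 2. Near $\zeta_j$.}
Let $\zeta\in\Omega_j$ and $|\zeta-\zeta_j|<3r(\zeta_j)$, so that $|\omega|\leq\kappa$. First evaluate $F_j$ at $\zeta$ with $G^0$ in place of $G$. Note that $\kappa|\tau_j|\geq U_j^2$, and that $d\omega/d\zeta=kw_j(\zeta_j)(1+o(1))$ near $\zeta_j$. By Lemma~\ref{lem:comm} and Proposition~\ref{prop:control}(4), the base point of each letter $(G^0)^{\pm1}$, except the rightmost one, satisfies $\Im\omega\geq c\kappa|\tau_j|$.

Such a base point is the center of a disc of radius $c|\tau_j|$, in the variable $\zeta$, on which $G$ is holomorphic. On this disc $G'=1+o(1)$ and, by \eqref{eq:v}, $|G-G^0|\leq C\|\gamma\|_0/\kappa$.

Now replace $G^0$ by $G$ in these letters. Replace the output of the rightmost letter by
$$
X_j^{-1}\big(g^0(X_j(\zeta))+s_j\xi\big),\qquad|\xi|<1.
$$
This moves that output by $(1+o(1))\xi$ in the chart $\omega$. All letters, and the other factors of $F_j$, have derivative $1+o(1)$. So all intermediate points move by $O(1/\kappa)=o(\tau_j)$ in the variable $\zeta$, and the evaluation remains defined. Its result is a holomorphic function
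\begin{equation}\label{eq:Phi}
\Phi(\omega,\xi)=\omega+\sigma+(1+o(1))\xi+O(\|\gamma\|_0+\kappa^{-9}).
\end{equation}
Off the arc $\Gamma=(\id+\phi)([-1,1])$, the analytic continuation of $F_j$ is
\begin{equation}\label{eq:near}
F_j(\omega)=\Phi\big(\omega,\,s_j^{-1}v_j(Y_j(\omega))\big).
\end{equation}
By \eqref{eq:v}, it differs from $\omega+\sigma$ by $O(1/\kappa)$. Together with \eqref{eq:far}, this gives
\begin{equation}\label{eq:all}
|F_j(\omega)-\omega-\sigma|\leq C\kappa(1+|\omega|)^{-2}\quad\text{on }\Omega_j\setminus\Gamma.
\end{equation}

\emph{Step 3. Linearization.}
The map $\id+\phi$ is injective on $\overline\HH$, so it sends $\HH$ into $\Omega_j\setminus\Gamma$. Thus $\mathcal N(\phi,\gamma)$ is holomorphic on $\HH$. For $|\omega|\geq5$ we use Cauchy's estimates with \eqref{eq:all}, and for $|\omega|\leq6$ we use \eqref{eq:v} and \eqref{eq:near}. For $\gamma=0$ we use \eqref{eq:far}. On the set \eqref{eq:big} we obtain
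$$
\|\mathcal N(\phi,\gamma)\|_2\leq C\kappa,\qquad\|\mathcal N(\phi,0)\|_2\leq C\kappa^{-7}.
$$
Return to $\|\phi\|_0\leq\kappa^{-3}$ and $\|\gamma\|_0\leq\kappa^{-6}$. For each $\omega\in\HH$, the value $\mathcal N(a\phi,b\gamma)(\omega)$ is holomorphic for $|a|<\varepsilon_1\kappa^3$, $|b|<\kappa^5$. Let $\mathcal L$ be its derivative in $b$ at $a=b=0$. Cauchy's formula in $(a,b)$ gives
\begin{equation}\label{eq:lin}
\|\mathcal L\|_2\leq C\kappa^{-4},\qquad
\|\mathcal N(\phi,\gamma)-\mathcal N(\phi,0)-\mathcal L\|_2\leq C\kappa\cdot\kappa^{-5}\cdot\kappa^{-3}=C\kappa^{-7}.
\end{equation}
This proves the first estimate of the lemma.

\emph{Step 4. The linear term.}
By \eqref{eq:all} with $\phi=0$, the function $\mathcal L$ extends to $\{\Im\omega>-U_j\}\setminus[-1,1]$, and is bounded there by $C\kappa^{-4}(1+|\omega|)^{-2}$. By \eqref{eq:near}, its jump across $[-1,1]$ is $\mu\chi\gamma$. Here $\mu=\partial_\xi\Phi(\omega,0)$, taken at $b=0$. By \eqref{eq:Phi}, $\mu=1+o(1)$ on $\D(0,5)$.

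For $l\geq1$, the $l$-th Fourier coefficient of $\Per\mathcal L$ is
$$
\int_{\R+i0}\mathcal L\,e^{-2\pi il\omega}d\omega=\int_{-1}^1\mu\chi\gamma\,e^{-2\pi il\omega}d\omega+\int_{\R-iU_j/2}\mathcal L\,e^{-2\pi il\omega}d\omega .
$$
The last integral is $O(e^{-\pi lU_j})$. Therefore, in $\mathcal B_{\rm per}$,
$$
\Per\mathcal L=\Pi\big(\gamma\Per(\mu\chi)\big)+O(e^{-U_j})=\gamma+o(\kappa^{-6}),
$$
because $\Per(\mu\chi)=1+o(1)$ in $C^2$ and $\kappa\leq CU_j^k$. With \eqref{eq:lin}, this proves the second estimate.
\end{proof}

\subsection{The fixed point}
\begin{proof}[Proof of Proposition~\ref{prop:main}]
In the chart $\omega$, the required horn map is $\id+a_j$, where
$$
a_j(\omega)=\sum_{l\geq1}A_{j,l}\,e^{2\pi il(\omega+w_j(\zeta_j))}.
$$
We have $\Im w_j(\zeta_j)\geq c\kappa_j$ and $\kappa_j\geq c(j+J)^{N+1}$. So \eqref{eq:temp} gives $\|a_j\|_0\leq e^{-c\kappa_j}$. By Lemma~\ref{lem:N}, for large $J$ the map
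$$
(\phi_j,\gamma_j)_j\longmapsto\Big(\sum_{l\geq1}\mathcal N_j\big(\cdot-(-1)^jl\big),\ \ \gamma_j-\Per\mathcal N_j+a_j\Big)_j
$$
sends $\mathcal K$ into itself.

This map is continuous. Indeed, along a convergent sequence in $\mathcal K$, each $v_j$ converges locally uniformly off its limit arc, and the series defining $g_\iota$ are uniformly dominated. So each $\mathcal N_j$ converges pointwise on $\HH$. Its sums converge by the bound in $\mathcal B_2$.

By the Schauder--Tychonoff theorem, there is a fixed point. At this point, $\Per\mathcal N_j=a_j$ and $\phi_j(\omega+\sigma)=\phi_j(\omega)+\mathcal N_j(\omega)$. The second identity says that $\id+\phi_j$ conjugates the translation by $\sigma$ to $F_j$. Hence, for large $\Im\omega$,
$$
F_j^{\circ l}\big(\omega+\phi_j(\omega)\big)-l\sigma=\omega+\phi_j(\omega+l\sigma)\longrightarrow
\begin{cases}\omega,&l\to-\infty,\\ \omega+a_j(\omega),&l\to+\infty.\end{cases}
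$$
These two limits are the repelling and the attracting Fatou coordinate. So the $j$-th horn map of $F$ is $\id+a_j$, for every $j\geq0$. Returning to the original coordinate adds only a bounded number of generators to $V$.
\end{proof}

\section{Proof of Theorem B: analytic classes of first return maps}

\subsection{The equivalence}
The implication $(2)\Rightarrow(1)$ is trivial.

$(1)\Rightarrow(3)$. A first return map is of logarithmic type, by Lemma~\ref{lem:log}. By \eqref{eq:upper}, its modulus is tempered. Now apply Proposition~\ref{prop:class}.

$(3)\Rightarrow(2)$. We may assume that $f$ is normalized. By Lemma~\ref{lem:jet}(1), there is $f_1=\zeta+P_1e^{-\lambda\zeta}+\ldots$ in $\mathcal P$, with $P_1$ monic of degree $d$. If $d=0$, all $S_\mu$ are polynomials, so $\res(f)=\res(f_1)=0$. In this case we put $f_0=f_1$.

If $d\geq1$, we put $f_0=f_1\circ f_2$, where $f_2=\zeta+P_2e^{-2\lambda\zeta}+\ldots\in\mathcal P$ and $P_2=c\zeta^{2d-1}+\ldots$. For $c=0$ we take $f_2=\id$. Composition with $f_2$ changes $S_\lambda$ by $-P_2/P_1^2$, hence the residue by $-c$. We choose $c$ so that $\res(f_0)=\res(f)$.

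By \eqref{eq:res}, $f_0$ has the formal invariants of $f$. The number of its generators is bounded in terms of $d=-m$. Apply Proposition~\ref{prop:main} with $n=34$ and with the modulus of $f$. The germ $f_0\circ V$ has the $11\lambda$-jet of $f_0$, hence the same formal invariants. By Proposition~\ref{prop:class}, it is analytically conjugate to $f$. Lemma~\ref{lem:glue} gives (2).

\subsection{A Dulac germ whose modulus is not tempered}
Let $w=e^\zeta$, and let $f$ be given by $w\mapsto w+1+a$, where
$$
a=\sum_{l\geq1}\frac{2^{-l}\,w^{-l-12}}{1-(\zeta/T_l)^{4l+1}/w}.
$$
We choose $T_1,j_1,T_2,j_2,\ldots$ in this order. The number $T_l>0$ is so large that $|\zeta/T_l|^{4l+1}\leq\frac12|w|^{1/2}$ on $\mathcal Q_1$, and on the parts $|w|>1$ of the horns $H_{j_{l'}}$ with $l'<l$. Expanding the geometric series, we see that $f$ is a parabolic Dulac germ, and that $w$ is its chart from Lemma~\ref{lem:w}.

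The integer $j=j_l$ is even and large. In this paragraph and the next two, $o(1)$ refers to $j\to\infty$, uniformly in the later choices. Put $Y=(\pi j/T_l)^{4l+1}$, and consider the half-plane $\Im w>Y/2$ of $H_j$. There, all denominators in $a$ except the $l$-th have modulus at least $1/2$. The function $w-(\zeta/T_l)^{4l+1}$ has derivative $1+o(1)$ in $w$, and is $o(Y)$ at $w=iY$. So it has a unique zero $w_*=iY(1+o(1))$. This zero is a pole of $a$, and
$$
|a|\leq C|w|^{-12}\big(1+|w-w_*|^{-1}\big).
$$

Descend from infinity along the vertical line through $w_*$, and stop at the first point where $|a|=1/4$. For $w$ on this half-line, all other points of the orbit of $w$ stay at distance at least $1/2$ from $w_*$. So both Fatou coordinates continue analytically along the half-line, with $\Psi_{\rm rep}=w+o(1)$ and $\Psi_{\rm att}=w+a+o(1)$.

Suppose that $|A_{j,n}|\leq\exp(nj^l)$ for all $n$. Then $E_j-\id$ is holomorphic and $o(1)$ for heights above $Y/2$. The identity $\Psi_{\rm att}=E_j\circ\Psi_{\rm rep}$ persists along the half-line, and gives $a=o(1)$ at its end. This is a contradiction for large $j$.

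We can therefore choose $j_l\geq 2$ so that $|A_{j_l,n}|>\exp(nj_l^{\,l})$ for some $n$. Since $l$ is arbitrary, the modulus of $f$ is not tempered. \hfill$\Box$

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
Each generator is the corner map of one of the model saddles, followed by an analytic diffeomorphism. For $L_a^{-1}$ we reverse the time. For an analytic germ we use $x\partial_x-y\partial_y$, whose corner map is the identity.

For each saddle, take a thin neighborhood of the two separatrix segments that join it to its transversals. Near each transversal, use the flow time and the coordinate on the transversal as a chart. Glue the exit chart of each saddle to the entry chart of the next, cyclically, by the identity in time and by the given diffeomorphism on the transversal.

After shrinking, we get an analytic surface with an analytic vector field, and a polycycle with the required return map. The polycycle is a two-sided simple closed curve, so a neighborhood of it embeds smoothly in $\R^2$. By the Grauert--Morrey theorem \cite{Gr}, analytic maps on a real analytic manifold are dense among smooth maps. So a smaller neighborhood embeds analytically.
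\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:log}]
First return maps are Dulac germs \cite[Section~24]{IY}. Logarithmic type is preserved by composition, and analytic germs have it. So it is enough to treat a corner map.

Straighten the separatrices and divide the field by a unit. It becomes $x\partial_x-y(a+B)\partial_y$, with $a>0$ and $B(0,0)=0$. Linearizing on $\{x=0\}$, we get $B(0,y)=0$. Multiplying $y$ by a function of $x$, we get $B(x,0)=0$. After rescaling, $|B|\leq C|xy|$ for $|x|,|y|\leq2$.

Put $x=e^{-\xi}$ and $y=e^{-\eta}$. Along a leaf, $d(\eta+a\xi)=-B\,d\xi$. Start at $(\xi,\eta)=(\zeta,0)$, and let $\xi$ run along the segment from $\zeta$ to $0$. As long as $|\eta+a\xi-a\zeta|\leq1/2$, we have $|y|<2$ and $|xy|\leq2e^{-\min(1,a)\Re\zeta}$. So $\eta+a\xi$ varies by at most $2C|\zeta|e^{-\min(1,a)\Re\zeta}$. This is less than $1/2$ on a logarithmic domain. The corner map therefore extends to that domain, and equals $a\zeta+O(1)$ there.

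For the second assertion, let $\phi=f-f^{\leq K}$. It is bounded on a logarithmic domain, and is $O(e^{-K'\zeta})$ on $\R$, with $K'>K$. For large $C$, the map $\zeta=\eta+C\log(\eta+2)$ sends the closed right half-plane injectively into that domain, and its image contains a logarithmic domain. The function $e^{K'\eta}\phi$ has exponential type, and is bounded on the positive real axis and on the imaginary axis. By the Phragm\'en--Lindel\"of theorem in the two quadrants, it is bounded. Thus $\phi=O(|\zeta|^{CK'}e^{-K'\zeta})$, which is $O(e^{-K\zeta})$ on a smaller logarithmic domain.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:jet}]
For $\delta>0$, let $L(\zeta)=\delta^{-1}L_1(\delta\zeta)=\zeta+\zeta e^{-\delta\zeta}+\ldots$. Consider a germ tangent to the identity whose first block is $Se^{-\mu\zeta}$, with $\mu>\delta$. The first block of its commutator with $L$ is the Lie bracket
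$$
\pm\big((\delta-\mu)\zeta S+\zeta S'-S\big)e^{-(\mu+\delta)\zeta},
$$
in which the polynomial has degree $\deg S+1$. So, for $\nu>\delta$, the $p$-fold commutator of $M_{\nu,c}$ with $L$ is the identity plus a leading term $c'c\,\zeta^pe^{-(\nu+p\delta)\zeta}$, with $c'\neq0$. Taking $\delta=\mu/(p+2)$ and $\nu=2\delta$ proves (1).

For (2), choose $\delta$ so that $\lambda_i-p\delta>\delta$ for all blocks $P_ie^{-\lambda_i\zeta}$ of the given $K$-jet and all $0\leq p\leq\deg P_i$. Let $\Sigma\ni0$ be the semigroup generated by $\delta$ and these numbers $\lambda_i-p\delta$. The formal series in the monomials $\zeta^pe^{-(\nu+p\delta)\zeta}$, $p\geq0$, $\nu\in\Sigma$, form a differential algebra that contains $L-\id$. Those involving only $\nu>\delta$ form a differential ideal $\mathcal I$.

By Taylor's formula, $\id+\mathcal I$ is a group normalized by $L$. It contains the given jet, and all the above commutators with $\nu\in\Sigma$, $\nu>\delta$. By composing with one of these commutators, we can cancel the leading monomial of any element of this group. Only finitely many monomials have exponent at most $K$. So finitely many steps reduce the given $K$-jet to that of the identity, which proves (2).
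\end{proof}

\end{document}
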